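\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Qb}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\Id}{\mathbf 1}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\osc}{\operatorname{osc}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\G}{\mathcal G}
\newcommand{\Rs}{\mathcal R}
\newcommand{\A}{\mathsf A}
\newcommand{\fh}{\mathfrak h}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}

\title{The Airy$_1$ process for non-attractive lattice gases with periodic initial configuration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle\sloppy

\begin{abstract}
We study driven lattice gases on $\Z$ whose generator differs from that of the TASEP by local terms with vanishing row and column sums. These terms are fixed and of arbitrary size. In general the process is not attractive and has no known exact solution. We prove that, from every periodic configuration of density $1/2$, the height fluctuations converge to the Airy$_1$ process. More generally, from deterministic H\"older profiles they converge to the KPZ fixed point. The proof combines a comparison of resolvents with a multiscale analysis of the relative entropy.
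\end{abstract}

\section{Introduction}

\emph{Periodic initial configurations.} Let the totally asymmetric simple exclusion process (TASEP) start with every second site occupied. Sasamoto~\cite{Sa} and Borodin, Ferrari, Pr\"ahofer and Sasamoto~\cite{BFPS} wrote its joint distributions as Fredholm determinants and identified the limit process. This is the Airy$_1$ process $\mathcal A_1$, whose one-point law is the GOE Tracy--Widom distribution. Two questions are discussed in~\cite{BFPS}: which initial conditions have the same limit, and whether the limit depends on the model. For the TASEP, the first was answered by the construction of the KPZ fixed point~\cite{MQR}.

\vspace{0.5em}\emph{Universality.} The second question has been answered for many solvable models, among them the polynuclear growth model~\cite{BFS}, the ASEP and the stochastic six-vertex model~\cite{ACH}. For finite-range exclusion in equilibrium, the sector condition~\cite{Va} compares resolvents with those of the TASEP up to constants~\cite{Se}, and this gives the KPZ exponent in a Laplace transform sense~\cite{QV}.

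The work closest to ours is that of Quastel and Sarkar~\cite{QS}, who introduced the comparison of transition probabilities with the TASEP by means of the sector condition. In the form recorded in~\cite{DZ}, their theorem on non-solvable exclusion processes requires a regime perturbative around the TASEP and random initial data. For speed-change models with weak asymmetry, convergence to the KPZ equation is proved in~\cite{Ya}. Fluctuation bounds for a class of monotone recursions are obtained in~\cite{KSZ}. That paper also reports recent preprints of Armstrong and of Bou-Rabee, Yang and Zhang on first and last passage percolation. These percolation models are monotone in the initial data as well.

\vspace{0.5em}\emph{The result.} We treat models with fixed rates and without monotonicity, started from deterministic data. Here is an example. Let $c_x(\eta)\ge0$ be the translates of any local function which does not depend on $\eta_x,\eta_{x+1}$. Subject to exclusion, a particle jumps
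\begin{equation}\label{example}
x\to x+1\ \text{ at rate }1+c_x(\eta),\qquad x+1\to x\ \text{ at rate }c_x(\eta).
\end{equation}
Already $c_x=\eta_{x+2}$ gives a process which is not attractive. We show that every such process has Airy$_1$ fluctuations from every periodic configuration of density $1/2$, with the constants of the TASEP. To our knowledge, convergence to the KPZ fixed point from deterministic data had not been proved for non-solvable, non-attractive lattice gases with fixed rates.

\vspace{0.5em}\emph{Method.} In an attractive model, deterministic data can be enclosed between data close to equilibrium. Without this device, one has to show that the large relative entropy of the initial state is dissipated, and that its dissipation does not deform the height profile. We use three ingredients.
\begin{enumerate}
\item Gradients of the forward and of the backward TASEP semigroup are almost orthogonal. By analytic continuation, the resolvents of the two models are then asymptotically equal. As a consequence, a given amount of entropy produces much less deformation than scaling would allow.
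\item On a ring, the entropy decays quickly as long as the profile stays flat.
\item With entropy $H$, information travels a distance of about $t^{2/3}H^{1/3}$ in time $t$.
\end{enumerate}
The gain in the first statement closes an induction over scales.

\vspace{0.5em}\emph{Outline.} Section~\ref{SModel} contains the results, and Section~\ref{STasep} the estimates on the TASEP that we need. The resolvents are compared in Section~\ref{SRes} and the processes in Section~\ref{SComp}. Sections~\ref{SEnt} and~\ref{SLoc} deal with entropy decay and locality, and Section~\ref{SInd} with the induction. Two auxiliary proofs are given in the appendices.

\section{Model and results}\label{SModel}

We encode $\eta\in\{0,1\}^\Z$ by a height function with $h(0)$ even and $h(x)-h(x-1)=1-2\eta_x$, interpolated linearly. A jump from $x$ to $x+1$ raises a local minimum at $x$ by $2$; the result is denoted by $h^x$. The generator of the TASEP is
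\[
L_0w(h)=\sum_{x\text{ local minimum of }h}\big(w(h^x)-w(h)\big).
\]

\noindent\textbf{Assumption (A).} $L=L_0+\sum_xB_x$ is a Markov generator in which the rates of the jumps $h\to h^x$ are bounded below by a positive constant. The $B_x$ are the translates of a matrix $B_0(h,h')$ whose row and column sums all vanish. For some $r_0$, the entry $B_0(h,h')$ is zero unless $h=h'$ outside $(-r_0,r_0)$, and it depends only on the increments of $h,h'$ in $[-r_0,r_0]$.

\vspace{0.5em}
The entries of $B_0$ may have either sign and any size. In (\ref{example}) the matrix $B_0$ is symmetric, so (A) holds. It also holds for finite-range exclusion with $p(1)>0$ and $\sum_kkp(k)=1$. Indeed, the generator of the jump $x\to x+k$ has column sums $\eta_{x+k}-\eta_x$, which telescope. Any local reversible dynamics with symmetric rates may be added to these examples.

\subsubsection*{Scaling limit}
For a large parameter $T$ put
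\[
\fh_T(s,x)=-T^{-1/3}\big(h_{2sT}(2xT^{2/3})-sT\big).
\]
Fix $\beta\in(0,1/10]$. We call $h_0$ \emph{admissible} if, for all $x,y$,
\begin{equation}\label{adm}
|h_0(x)-h_0(y)|\le\beta^{-1}T^{1/3}\big(T^{-\beta}+d^\beta+d\big),\qquad d=|x-y|T^{-2/3}.
\end{equation}

\begin{thm}\label{ThmMain}
Assume (A). Let $0<s_1<\dots<s_k$, and let $F_1,\dots,F_k$ be bounded functionals, Lipschitz for the supremum norm on some compact interval. Then
\[
\lim_{T\to\infty}\Big(\E\prod_{i=1}^kF_i(\fh_T(s_i,\cdot))-\E^{\rm TASEP}\prod_{i=1}^kF_i(\fh_T(s_i,\cdot))\Big)=0,
\]
uniformly over admissible initial conditions with $h_0(0)=0$.
\end{thm}

The following is proved for the TASEP in~\cite{MQR}. If $\fh_T(0,\cdot)\to\fh_0$ locally uniformly, under a uniform linear bound, then the finite-dimensional distributions of $\fh_T$ converge to those of the KPZ fixed point started from $\fh_0$. For $\fh_0=0$ the limit at time $1$ is $2^{1/3}\mathcal A_1(2^{-2/3}x)$. Theorem~\ref{ThmMain} therefore gives the next two statements.

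\begin{thm}
Assume (A). If the initial conditions are admissible and $\fh_T(0,\cdot)\to\fh_0$ locally uniformly, then $\fh_T$ converges to the KPZ fixed point started from $\fh_0$, in the sense of finite-dimensional distributions in space and time.
\end{thm}

\subsubsection*{Periodic initial configuration}
\begin{thm}
Assume (A), and start from any periodic configuration of density $1/2$. In the sense of finite-dimensional distributions,
\[
\lim_{t\to\infty}\frac{h_t(2ut^{2/3})-t/2}{-t^{1/3}}=\mathcal A_1(u).
\]
In particular, $\Pb(h_t(0)\ge t/2-st^{1/3})\to F_{\rm GOE}(2s)$.
\end{thm}

\noindent\textbf{Remark:} Under (A) the Bernoulli measures are invariant and the flux is $\rho(1-\rho)$. Other fluxes, other densities and wedge initial data are not treated here.

\subsubsection*{Conventions}
The constants $C,c>0$ depend only on the model and on $\beta$. The letter $K$ denotes a power of $\log T$ whose exponent depends only on the model and may increase from one occurrence to the next. The letters $M,\Lambda$ denote powers of $\log T$ that we choose; $K$ never depends on them.

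A quantity is \emph{negligible} if it is $O(e^{-c\log^4T})$. An event holds \emph{w.o.p.}\ if its complement has negligible probability. Some statements have hypotheses that hold w.o.p. Their proofs bound the error in the conclusion by $T^C$ times the exceptional probability in the hypotheses, plus a negligible term. They can thus be iterated $C\log T$ times.

Until Section~\ref{SInd} we work on \emph{rings}, that is, with $N$-periodic height functions, where $N\le T^{5/4}$ is a power of two. All heights are bounded by $T^3$ w.o.p., and we include this in every good event. The \emph{light cone bound} is the standard fact that, in the graphical construction, information travels a distance $R\ge Cu$ in time $u$ with probability at most $Ce^{-cR}$.

Let $\mu$ give mass $2^{-N}$ to each height function. It is invariant for $P_u=e^{uL}$ and $P^0_u=e^{uL_0}$. An \emph{edge} is a pair $(h,x)$ with $x$ a local minimum of $h$; it has mass $2^{-N}$ too. The distance between two edges is $\max(|x-x'|,\|h-h'\|_\infty)$. Put $\nabla w(h,x)=w(h^x)-w(h)$. Norms without index are $L^2$ norms or operator norms.

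The configurations in a window with fixed boundary heights form a connected graph. Hence (A) gives
\begin{equation}\label{sector}
\begin{gathered}
B:=L-L_0=-\nabla^*\A\nabla,\\
\Re\langle w,-L_0w\rangle=\tfrac12\|\nabla w\|^2,\qquad\Re\langle w,-Lw\rangle\ge c\|\nabla w\|^2 .
\end{gathered}
\end{equation}
Here $\A$ is a bounded matrix with local entries, connecting only edges that differ in a window of bounded size. We often use Schur's test: the squared norm of a matrix is at most the product of its largest absolute row and column sums.

Finally, we say that \emph{the entropy at time $t$ is at most $H$} if there is an event $\Omega$, determined by the past and holding w.o.p., such that $\Pb(h_t=h,\Omega)\le e^H\mu(h)$ for all $h$. This property persists at later times.

\section{Estimates for the TASEP}\label{STasep}

When the clock at $y$ rings, the TASEP replaces $h(y)$ by $\min\{h(y)+2,h(y\pm1)+1\}$. Therefore
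\begin{equation}\label{var}
h_u(y)=\min_z\,[h(z)+W_u(z,y)],
\end{equation}
where $W_u(z,y)$ is the least cost of a nearest-neighbour path from $(z,0)$ to $(y,u)$. A path pays $1$ for each step and $2$ for each clock ring it meets. In particular the evolution is a contraction for $\|\cdot\|_\infty$. By time reversal, exchanging the two arguments of $W_u$ preserves its joint law.

Let $p_u(x)=(u+x^2/u)/2$ for $|x|\le u$, and $p_u(x)=|x|$ otherwise. On $\Z$, for $u\ge1$ and all $x$,
\begin{equation}\label{tail}
\Pb\big(|W_u(0,x)-p_u(x)|\ge b\big)\le C\exp\big(-c\min(b^{3/2}u^{-1/2},b)\big).
\end{equation}
Indeed, $W_u(0,x)\ge|x|+2k$ means that the exponential last passage time to $(|x|+k,k)$ is at most $u$. That time is distributed as the largest eigenvalue of a Laguerre ensemble~\cite{Jo}. For $b\le u$, (\ref{tail}) follows from~\cite[Theorem~2]{LR}, which is uniform in the aspect ratio. For larger $b$ one uses $|x|\le W_u\le|x|+2\,{\rm Poisson}(u)$.

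Let $S_uh(y)=\inf_{z\in\mathbb R}[h(z)+p_u(y-z)]$ be the Hopf--Lax semigroup. It is a contraction too, and it preserves the sets
\[
\Lip(\lambda,b)=\{h:|h(x)-h(y)|\le\lambda|x-y|+b\ \text{for all }x,y\}.
\]
We write $\G_u=\Lip(Ku^{-1/3},Ku^{1/3})$. The next lemma is the usual comparison with stationary profiles~\cite{CP,BBS}. It is proved in Appendix~\ref{AppT}.

\begin{lem}\label{LemT}
Consider the TASEP on a ring, and let $1\le u\le N^{3/2}/K$ and $Ku^{-1/3}\le\lambda\le c\min(1,N/u)$. The following hold w.o.p., simultaneously for all $h$; part (a) does not involve $\lambda$.
\begin{enumerate}
\item[(a)] $\|h_u-S_uh\|_\infty\le Ku^{1/3}$.
\item[(b)] If $h\in\Lip(\lambda,\lambda^2u)$, the minimizers in (\ref{var}) satisfy $|z-y|\le4\lambda u$.
\item[(c)] For each site $x$ there are random walks $Z^\pm$, each with i.i.d.\ $\pm1$ steps of mean $\pm30\lambda$, such that for $y,z$ within $10\lambda u$ of $x$,
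\[
Z^-(y+1)-Z^-(y)\le W_u(z,y+1)-W_u(z,y)\le Z^+(y+1)-Z^+(y).
\]
The steps of $Z^+$ to the right of $x$ are independent of the steps of $Z^-$ to the left of $x$.
\end{enumerate}
\end{lem}

For $h$ as in (b), the increments of $h_u$ within $\lambda u$ of $x$ thus lie between those of $Z^-$ and $Z^+$. Since $\lambda^{-2}\le\lambda u$, w.o.p.
\begin{equation}\label{holder}
|h_u(y)-h_u(y')|\le K|y-y'|^{1/2}\quad\text{for }|y-y'|\le\lambda^{-2}.
\end{equation}

For any trajectory and any time interval $I=[t,t']$ put
\[
\xi(I)=\|h_{t'}-S_{t'-t}h_t\|_\infty .
\]
This is subadditive under concatenation of intervals.

\begin{lem}\label{LemSlope}
Let $I_1,\dots,I_k$ be consecutive intervals with $|I_j|\le8|I_{j+1}|$ and $\xi(I_j)\le\lambda^2|I_j|$. If the oscillation of the height at the start of $I_1$ is at most $\lambda^2|I_1|$, then the height at the end of $I_k$ belongs to $\Lip(Ck\lambda,2\lambda^2|I_k|)$.
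\end{lem}
\begin{proof}
Let $h\in\Lip(\nu,b)$. There is a minimizer for $S_uh(y)$ at some distance $d\le u$ from $y$. If $d>\nu u$, comparison with the point at distance $\nu u$ gives $(d-\nu u)^2\le2ub$. Hence $S_uh\in\Lip(\nu+\sqrt{2b/u},0)$. Apply this to each interval in turn.
\end{proof}

\section{Comparison of resolvents}\label{SRes}

In this section we prove the following.

\begin{thm}\label{ThmRes}
Let $\exp((\log T)^{1/3})\le\tau\le N^{3/2}/K$ and $\Re\zeta=1/\tau$. Then
\[
\big\|\Id_{\G_\tau}\big((\zeta-L)^{-1}-(\zeta-L_0)^{-1}\big)\big\|\le\varrho\,\tau,\qquad\varrho=e^{-c(\log\log T)^2}.
\]
\end{thm}

Note that $\varrho$ is smaller than every negative power of $\log T$.

\subsubsection*{The evolution of gradients}
Flips at distinct local minima commute. It follows that $\nabla L_0=\hat L\nabla$, where
\[
\hat LF(h,x)=\sum_{y\ne x}\big(F(h^y,x)-F(h,x)\big)+\sum_{y=x\pm1}F(h^x,y)-F(h,x).
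\]
The first sum is over local minima of $h$, the second over local minima of $h^x$. Thus $\nabla P_u^0=V_u\nabla$, where $V_u=e^{u\hat L}$ has nonnegative entries.

In $\hat L$, the column of an edge $(h',x')$ has one off-diagonal entry $1$ for each local maximum of $h'$. Maxima and minima are equal in number, so $V_u^*$ is a Markov kernel. Under it the height function performs the reversed TASEP, and the marked site makes nearest-neighbour steps at rate at most $2$. This is the particle--hole pair of~\cite{FP}. Applying $\nabla P_u^0$ to $\frac12\sum_yh(y)$ shows that the row sums of $V_u$ are
\[
\pi_u(h,x)=\E\,\#\{y:x\text{ is the only minimizer in (\ref{var})}\}\le C(1+u).
\]
The map $h\mapsto-h$ exchanges $L_0$ and $L_0^*$. So $\nabla P_u^{0*}=\tilde V_u\nabla$, where $\tilde V_u^*$ is a Markov kernel driven by the forward TASEP. We denote the row sums of $\tilde V_u$ by $\tilde\pi_u$.

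\begin{lem}\label{LemOrth}
Let $\sigma\ge K$ and $1\le u\le N^{1/2}$. Let $X$ be a matrix on edges with $\|X\|\le1$, whose entries vanish between edges at distance more than $\sigma$. Then
\[
\|\Id_{\G_u}\tilde V_u^*XV_u\|\le\sigma^Cu^{-c}.
\]
\end{lem}
\begin{proof}
Since $\|V_u\|,\|\tilde V_u\|\le C\sqrt u$, we may assume $\sigma\le u^{1/100}$. Take $\lambda=Ku^{-1/3}$ and $r=\lfloor\lambda^{-2}/\log^5T\rfloor$. For an edge $e=(h,x)$ put $g_\pm(z)=h(x\pm z)-h(x)$, $0\le z\le r$. With $Y$ a standard Brownian motion, let
\[
\omega(g)=\Pb(C\sigma+Y+g\ge0\text{ on }[0,r]).
\]
We claim that if $h\in\G_u$ and $e'$ is within distance $\sigma$ of $e$, then, up to negligible terms,
\begin{equation}\label{pibound}
\pi_u(e')\le Ku^{2/3}\omega(g_+)\omega(g_-),\qquad\tilde\pi_u(e)\le Ku^{2/3}\omega(-g_+)\omega(-g_-).
\end{equation}
By Lemma~\ref{LemT}(b), only $Ku^{2/3}$ sites $y$ contribute to $\pi_u(e')$. Write $e'=(h',x')$ and apply Lemma~\ref{LemT}(c) to the first argument of $W_u$. If $x'$ is a minimizer for $y$, then $h'+Z^+$ stays above its value at $x'$ on the right of $x'$, and $h'+Z^-$ does so on the left. These two events are independent. On $r$ steps, the likelihood ratio of $Z^\pm$ to the symmetric walk is bounded off a negligible event. The Koml\'os--Major--Tusn\'ady coupling replaces the walk by $Y$ with error $K\le\sigma$, and passing from $e'$ to $e$ costs $C\sigma$. This gives the first bound. The second follows by $h\mapsto-h$.

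Call $g$ \emph{rough} if, for at least half of the $j$ with $r^{1/2}\le4^j\le r/2$, its oscillation on $[4^j,2\cdot4^j]$ is at least $\delta2^j$. Here $\delta$ is a small constant. Let $E$ be the set of edges with $h\in\G_u$ (for a larger $K$) and $g_+$ rough. By (\ref{pibound}) and Lemma~\ref{LemBM},
\begin{equation}\label{product}
\tilde\pi_u(e)\pi_u(e')\le\sigma^Cu^{-c}\quad\text{if $e\in E$ and $e'$ is within $\sigma$ of $e$.}
\end{equation}

Next, the chain $\tilde V_u^*$ started in $\G_u$ ends in $E$ with probability at least $1-u^{-30}$. Indeed, the final height is in $\G_u$ by Lemma~\ref{LemT}(a). Near any given site its increments dominate those of a walk $Z^-$. This walk rises by $\delta2^j$ somewhere in $[4^j,2\cdot4^j]$, independently in $j$, with a probability that tends to $1$ as $\delta\to0$. For small $\delta$, roughness at a given site thus fails with probability at most $u^{-40}$. The marked site moves less than $u^2$ w.o.p., so a union bound applies. By Schur's test, $\|\Id_{\G_u}\tilde V_u^*\Id_{E^c}\|\le u^{-10}$.

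Finally, split the edges into the set $\{\pi_u\le u^{-10}\}$ and $C\log u$ dyadic classes $E_p=\{p/2<\pi_u\le p\}$. The first set contributes at most $Cu^{-4}$. For the others, Schur's test gives $\|\Id_{E_p}V_u\|^2\le p$. By (\ref{product}), the range of $\Id_EX\Id_{E_p}$ is supported where $\tilde\pi_u\le2\sigma^Cu^{-c}/p$. On such functions the squared norm of $\tilde V_u^*$ is at most $2\sigma^Cu^{-c}/p$. Multiplying and summing over $p$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmRes}]
\emph{Step 1: analytic continuation.} By (\ref{sector}), $L_0+\theta B$ is dissipative for $\theta$ in a fixed complex neighbourhood of $[0,1]$. There $(\zeta-L_0-\theta B)^{-1}$ is analytic and has norm at most $\tau$. Let $\Rs=(\zeta-L_0)^{-1}$ and $n_0=\lceil(\log\log T)^2\rceil$. We shall prove
\begin{equation}\label{taylor}
\|\Id_{\G_\tau}\Rs(B\Rs)^n\|\le2^{-n_0}\tau,\qquad1\le n\le n_0 .
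\end{equation}
Together with Cauchy's estimates for $n>n_0$, this bounds $\Id_{\G_\tau}((\zeta-L_0-\theta B)^{-1}-\Rs)$ by $C2^{-n_0}\tau$ on a fixed small disc around $0$. The two-constants theorem then gives the result at $\theta=1$.

\emph{Step 2: time scales.} Write $\Rs[m]=\int_0^\infty m(v)e^{-\zeta v}P_v^0\,dv$. If $m$ is the Fourier transform of a measure of bounded mass, $\Rs[m]$ is a superposition of resolvents, and (\ref{sector}) yields
\begin{equation}\label{energy}
\|\nabla\Rs[m]\nabla^*\|\le C,\qquad\|\nabla\Rs[m]\|+\|\Rs[m]\nabla^*\|\le C\sqrt\tau .
\end{equation}
This covers all the cutoffs below, as well as their shifts and derivatives.

Fix a smooth $\chi$ with $\Id_{[-1,1]}\le\chi\le\Id_{[-2,2]}$. In (\ref{taylor}), replace the first and the last resolvent by $\Rs[1-\chi(\cdot/\sqrt\tau)]$. Since $\int_0^\infty\|\nabla P_v^0w\|^2dv\le\|w\|^2$, and likewise for the adjoint, the error is at most $C^n\tau^{3/4}$.

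Let $J=\lceil\log_2n_0\rceil+1$ and $u_j=\exp(n_0^{2j+2})$ for $0\le j\le J$. Then $u_0\ge K$ and $u_J\le\tau^{1/100}$. Split each inner resolvent by the partition of unity
\[
m_0=\chi(\cdot/u_1),\qquad m_j=\chi(\cdot/u_{j+1})-\chi(\cdot/u_j),\qquad m_J=1-\chi(\cdot/u_J).
\]
We say that $\Rs[m_j]$ has class $j$, and that the two outer factors have class $J$.

In each resulting product there are $j\ge1$ and two factors of class at least $j$ between which all factors, if any, have class at most $j-2$. Otherwise, for every $j\ge1$, there would be a factor of class $j-1$ between any two consecutive factors of class at least $j$. The number of gaps would double $J$ times, giving $n\ge2^J>n_0$. Fix such a pair and put $u=u_j$.

\emph{Step 3: the middle of the product.} The cutoffs of the two selected factors vanish on $[0,u]$. We can therefore extract $e^{-\zeta u}P^0_u$ from each, shifting its cutoff. From the right one we also extract $(C+\zeta-L_0)^{-1}$, by means of
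\begin{equation}\label{parts}
(C+\zeta-L_0)\Rs[m]=m(0)+\Rs[Cm+m'].
\end{equation}
Up to a scalar of modulus at most $1$, the product becomes
\begin{equation}\label{factor}
U_1\,\tilde V_u^*\,X\,V_u\,U_2,\qquad X=\A\,\hat\Rs_1\hat B\cdots\hat\Rs_k\hat B\,(C+\zeta-\hat L)^{-1},
\end{equation}
with $0\le k<n$. Here $U_1$ begins with $\Id_{\G_\tau}$ and ends with $\nabla^*$, while $U_2$ begins with $\nabla$. By (\ref{energy}), $\|U_1\|\|U_2\|\le C^n\tau$. The $\hat\Rs_i$ are the factors between the pair, with $V_v$ in place of $P^0_v$; they involve only times $v\le2u_{j-1}$. The operator $\hat B$ satisfies $\nabla B=\hat B\nabla$. It acts on $F(\cdot,x)$ as the sum of the $B_y$ with $|y-x|>r_0+1$, plus a bounded local matrix which accounts for the remaining $y$.

Let $\mathcal H_1$ be the space of edge functions with squared norm
\[
\|F\|^2+2^{-N}\sum_{(h,x)}\sum_{y\ne x}|F(h^y,x)-F(h,x)|^2,
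\]
and let $\mathcal H_{-1}$ be its dual. Then $\hat B:\mathcal H_1\to\mathcal H_{-1}$ is bounded. For large $C$, the operator $C-\hat L$ is coercive on $\mathcal H_1$, so $(C+\zeta-\hat L)^{-1}:\mathcal H_{-1}\to\mathcal H_1$ is bounded. Using (\ref{parts}) for $\hat L$ once on each side, and $\|V_v\|^2\le C(1+v)$, we see that $\hat\Rs_i:\mathcal H_{-1}\to\mathcal H_1$ has norm at most $Cu_{j-1}^2$. Hence $\|X\|\le u_{j-1}^{Cn}$.

Put $\sigma=u_{j-1}^2$. In time $2nu_{j-1}+K$, the chain $V^*$, interrupted by at most $n$ local changes, moves a distance more than $\sigma$ with negligible probability. The absolute row and column sums of each factor of $X$ are at most $T^C$. By Schur's test, the entries of $X$ at distance more than $\sigma$ form an operator of negligible norm.

\emph{Step 4: regularity.} We claim that $U_1\Id_{\G_u^c}$ has negligible norm. Up to negligible terms, the entries of $U_1$ are bounded by $T^{Cn}$ times a mixture of transition probabilities of a TASEP which starts in $\G_\tau$, runs for a time in $[\sqrt\tau/2,K\tau]$, and undergoes at most $n$ local changes. By contraction these changes alter the heights by at most $Cn$. At time $\sqrt\tau/2$ before the end, the unchanged TASEP is in $\G_\tau$, for a larger $K$, by Lemma~\ref{LemT}(a). Now (\ref{holder}), with $\lambda=\tau^{-1/13}$, shows that it ends in $\G_u$ w.o.p. Schur's test proves the claim.

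We can now apply Lemma~\ref{LemOrth} to (\ref{factor}). Its norm is at most $C^n\tau u_{j-1}^{Cn}u_j^{-c}\le\tau u_1^{-c/2}$. There are at most $(J+1)^n$ products, and (\ref{taylor}) follows.
\end{proof}

\section{Comparison at finite entropy}\label{SComp}

We begin with a comparison which loses a constant factor.

\begin{lem}\label{LemCrude}
Let $f\ge0$ solve $\partial_tf=L^*f$. Let $v>0$ solve $(\partial_t+L_0)v=0$ with $|\nabla\log v|\le C$. For a small constant $\alpha>0$,
\[
\frac d{dt}\langle f^2,v^\alpha\rangle\le0,\qquad\frac d{dt}\langle f,\log v\rangle\le C\|\nabla\sqrt f\|^2 .
\]
\end{lem}
\begin{proof}
Put $U=\|v^{\alpha/2}\nabla f\|$ and $Z=\|v^{\alpha/2}f\nabla\log v\|$. Since $\mu$ is invariant, the first derivative is at most $\langle f^2,(\partial_t+L)v^\alpha\rangle-cU^2$. By concavity, $\langle f^2,(\partial_t+L_0)v^\alpha\rangle\le-c\alpha Z^2$. Since $\A$ is local, $|\langle\nabla f^2,\A\nabla v^\alpha\rangle|\le C\alpha(UZ+U^2)$. The sum is nonpositive for small $\alpha$. In the same way, with $U=\|\nabla\sqrt f\|$ and $Z=\|\sqrt f\,\nabla\log v\|$, the second derivative is at most $-cZ^2+C(UZ+U^2)$.
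\end{proof}

\begin{lem}\label{LemMarks}
Suppose that the entropy at time $t$ is at most $H$, where $H\ge K$, and that $t'-t\le N^{3/2}/K$. Then w.o.p.\ one can mark at most $H$ times so that every interval $I\subset[t,t']$ satisfies
\begin{equation}\label{marks}
\xi(I)\le K(1+|I|)^{1/3}(1+\#\{\text{marks in }I\})^{2/3}.
\end{equation}
\end{lem}
\begin{proof}
Call a dyadic interval of length $u\ge1$ bad if $\xi>3Ku^{1/3}$, with $K$ as in Lemma~\ref{LemT}. Fix a site $y$, a sign and an integer $l$ with $|l|\le2T^3$. Let $E=\{h:l\le S_uh(y)<l+1\}$ and
\[
\Phi(h)=\min\big\{(\pm(h(y)-l)-2Ku^{1/3})_+,\ c\log^4T\big\}.
\]
By Lemma~\ref{LemT}(a), $P_u^0e^\Phi\le2$ on $E$. By contraction, $|\nabla\log P^0_se^\Phi|\le2$. So Lemma~\ref{LemCrude} shows that $\Id_EP_u\Id_{\{\Phi=c\log^4T\}}$ has negligible norm. Summing over $y$, $l$ and the sign, the restriction of $P_u$ to bad transitions has norm at most $e^{-c\log^4T}$.

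The probability of finding $k$ bad intervals of one length, on the event defining the entropy bound, is thus at most $e^HT^{Ck}e^{-ck\log^4T}$. This is negligible for $k=\lceil H/\log^2T\rceil$. Mark the midpoints of the bad intervals of all lengths.

Tile $I$ by $C\log T$ dyadic intervals and two pieces shorter than $1$. Bisect bad intervals until only good ones and unit ones remain. Each bisection uses one mark, and w.o.p.\ $\xi\le K$ on all intervals of length at most $1$. Subadditivity and H\"older's inequality give (\ref{marks}).
\end{proof}

We shall obtain tail bounds by conditioning on the bad event, and we need one general inequality. Let $\Pb'$ be a path law which is Markov with generator $L$ from some time on, and let $\Qb\ll\Pb'$. Denote by $\kappa(s)$ the relative entropy of $\Qb$ with respect to $\Pb'$ up to time $s$. Let $g_s$ be the $\mu$-density of $h_s$ under $\Qb$, and $H_s=\langle g_s,\log g_s\rangle$.

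The law of $(h_s,h_{s+u})$ under $\Qb$ has entropy at most $\kappa(s+u)-\kappa(s)$ relative to $\mu(h)g_s(h)P_u(h,h')$. Its entropy relative to $\mu(h)P_u(h,h')g_{s+u}(h')$ differs from the previous one by $H_s-H_{s+u}$. Relative entropy dominates the squared Hellinger distance, so
\begin{multline}\label{hell}
\sum_{h,h'}\mu(h)P_u(h,h')\big(\sqrt{g_s(h)}-\sqrt{g_{s+u}(h')}\big)^2\\
\le4(\kappa(s+u)-\kappa(s))+2(H_s-H_{s+u}).
\end{multline}

Lemma~\ref{LemMarks} allows a deformation $Kt^{1/3}H^{2/3}$ in time $t$. Theorem~\ref{ThmRes} improves this by any power of $\log T$.

\begin{prop}\label{PropComp}
Let $M$ be a power of $\log T$. Suppose that $H\ge K$, $t\le N^{3/2}/K$ and $\tau:=t/(MH)\ge\exp((\log T)^{1/3})$. Suppose that the entropy at time $t$ is at most $H$, and that $\osc h_t\le t^{1/3}H^{2/3}$ w.o.p. Let $\Omega$ be the intersection of these two good events with that of Lemma~\ref{LemMarks} for $[t,4t]$.

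Consider at most $H$ disjoint intervals $I=[I^-,I^+]\subset[2t,4t]$, and functions $\Phi_I$ which are $1$-Lipschitz for $\|\cdot\|_\infty$. Let $\Gamma_0$ be an event determined before the first interval, with $\Pb(\Gamma_0)\ge e^{-H}$. Let $\Gamma\subset\Gamma_0\cap\Omega$ satisfy $\Pb(\Gamma\,|\,\Gamma_0)\ge e^{-H/M}$. Then
\begin{equation}\label{comp}
\sum_I\E\big[\Phi_I(h_{I^+})-P^0_{|I|}\Phi_I(h_{I^-})\,\big|\,\Gamma\big]\le Kt^{1/3}H^{2/3}M^{-1/3}.
\end{equation}
\end{prop}
\begin{proof}
Let $\Qb=\Pb(\cdot\,|\,\Gamma)$ and $\delta=K\tau^{1/3}$. We must bound the left side by $K\delta H$. For a point $z=(s,h)$ with $s\in I$, put $\varphi(z)=P^0_{I^+-s}\Phi_I(h)$ and $g(z)=g_s(h)$. The function $\varphi$ is $1$-Lipschitz in $h$, and it is a martingale along the TASEP. By Lemma~\ref{LemT}(a), its increment along any trajectory over $I'\subset I$ is at most $\xi(I')+K(1+|I'|)^{1/3}$ in modulus.

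\emph{Step 1: regular points.} Let $G$ be the set of $(s,h)$ such that $h\in\G_\tau$ and $s$ lies in some $I$, at distance at least $\tau\log^4T$ from $I^+$. By the maximal inequality, for all $s$ outside a set of measure $CH\tau$, every interval $[s-u,s]$ contains at most $u/\tau$ marks. For such $s$ apply Lemma~\ref{LemSlope} with $\lambda^2=K\tau^{-2/3}$. As division points use $t$, $s$ and those points $s-2^j\tau$, $j\ge0$, which exceed $(s+t)/2$. We get $h_s\in\G_\tau$. On $\Omega$ the trajectory therefore spends a time at most $KH\tau$ outside $G$ during the intervals $I$.

Cut the intervals at the points of an independent Poisson process of intensity $1/\tau$. W.o.p.\ all pieces are shorter than $\tau\log^4T$. By (\ref{marks}), the increment of $\varphi$ over a piece is then at most $\delta$ times one plus its number of marks. The pieces which come first in their interval, start outside $G$, or contain a mark contribute at most $K\delta H$ in expectation.

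Let $q$ be the measure of the pair $z=(s,h_s)$, $z'=(s+u,h_{s+u})$ under $ds\otimes\tau^{-1}e^{-u/\tau}du\otimes\Qb$, restricted to $z\in G$. We discard the negligible part $u>\tau\log^4T$. With $Y=\varphi(z')-\varphi(z)$, it remains to show that
\begin{equation}\label{goal}
\int Y\Id_{|Y|\le\delta}\,dq\le C\delta\tau H .
\end{equation}
Counting marks also gives $q(|Y|>\delta)\le C\tau H$.

\emph{Step 2: removing the conditioning.} On $L^2(ds\otimes\mu)$ define
\[
\mathsf Kw(s,\cdot)=\tau^{-1}\int_0^\infty e^{-u/\tau}P_uw(s+u,\cdot)\,du,
\]
and define $\mathsf K^0$ likewise. By Theorem~\ref{ThmRes} and Plancherel's identity in $s$, $\|\Id_G(\mathsf K-\mathsf K^0)\|\le\varrho$. Let $q_1$ be the measure $\Id_G(z)g(z)\,dz\,\mathsf K(z,dz')$.

Use (\ref{hell}) with $\Pb'=\Pb(\cdot\,|\,\Gamma_0)$. Here $\kappa\le H/M$ and $-C\log T\le H_s\le3H$. By the Pinsker and Cauchy--Schwarz inequalities, the total variation of $q-q_1$ is at most $C\sqrt{t\tau H/M}=C\tau H$. It thus suffices to prove (\ref{goal}) for $q_1$. Integrating (\ref{hell}) in $s$ and $u$, we obtain
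\begin{equation}\label{exc}
q_1\big(|Y|>\delta\ \text{ or }\ |\log g(z')-\log g(z)|>1\big)\le C\tau H .
\end{equation}

\emph{Step 3: level sets.} For $i,j\in\Z$ put
\begin{align*}
G_{ij}&=\{z\in G:\ i\delta\le\varphi<(i+1)\delta,\ e^j\le g<e^{j+1}\},\\
E_{ij}&=\{z:\ (i-1)\delta\le\varphi\le(i+2)\delta,\ e^{j-1}\le g\le e^{j+2}\},
\end{align*}
and $w_{ij}=(\varphi-(i-1)\delta)\Id_{E_{ij}}$, which takes values in $[0,3\delta]$. For $z\in G_{ij}$,
\[
Y\Id_{|Y|\le\delta}=w_{ij}(z')+(i-1)\delta-\varphi(z)
\]
outside the event in (\ref{exc}). On that event the two sides differ by at most $C\delta$.

Under $\mathsf K^0$, the increment $Y$ has mean zero and $|Y|\le\delta$, both up to negligible errors. Hence $\mathsf K^0w_{ij}(z)\le\varphi(z)-(i-1)\delta$, again up to a negligible error. What remains is
\begin{align*}
\sum_{i,j}\langle g\Id_{G_{ij}},(\mathsf K-\mathsf K^0)w_{ij}\rangle
&\le C\varrho\delta\sum_{i,j}\Big(e^j\!\int_{G_{ij}}g\Big)^{1/2}\Big(e^{-j}\!\int_{E_{ij}}g\Big)^{1/2}\\
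&\le C\varrho\delta t,
\end{align*}
since the $E_{ij}$ have bounded overlap. Finally $\varrho t=\varrho M\tau H\le\tau H$.
\end{proof}

\begin{cor}\label{CorComp}
Under the hypotheses on $t,H,M$ of Proposition~\ref{PropComp}, any fixed family of at most $H/(KM)$ disjoint intervals in $[2t,4t]$ satisfies w.o.p.
\[
\sum_I\xi(I)\le Kt^{1/3}H^{2/3}M^{-1/3}.
\]
\end{cor}
\begin{proof}
Suppose that the bound fails on a part of $\Omega$ of probability at least $e^{-\log^4T}$. Fix for each $I$ the site $y_I$ and the sign at which $\xi(I)$ is attained. Some choice leaves an event $\Gamma$ of probability at least $e^{-H/M}$. Take $\Phi_I(h)=\pm h(y_I)$. By Lemma~\ref{LemT}(a), the left side of (\ref{comp}) is at least $\E[\sum\xi(I)\,|\,\Gamma]-K\sum(1+|I|)^{1/3}$. The last sum is at most $Ct^{1/3}(H/M)^{2/3}$. This contradicts (\ref{comp}) once $K$ is increased.
\end{proof}

\section{Decay of the entropy}\label{SEnt}

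\subsubsection*{The initial layer}
Put $\varepsilon=\exp(-(\log T)^{2/5})$ and $t_1=T^{1/3-\beta/5}$.

\begin{prop}\label{PropBase}
For admissible data on a ring with $N\ge T^{1/3}$, the entropy at time $t_1$ is at most $\varepsilon N$.
\end{prop}
\begin{proof}
Let $f_t$ be the $\mu$-density of $h_t$, $s(t)=N^{-1}\langle f_t,\log f_t\rangle$ and $D=\|\nabla\sqrt{f_t}\|^2$. Then $-CN^{-1}\log T\le s\le1$ and $Ns'\le-cD$. Define the mean lag
\[
m(t)=N^{-1}\E\sum_y\big(h_0(y)+t/2-h_t(y)\big).
\]
For $T^{1/3-\beta/4}\le t'\le t/2$ and $t\le t_1$ we show that
\begin{equation}\label{lag}
c\,t\,s(t)-t^{0.95}\le m(t)\le Ct\,(s(t')-s(t))+Ct'+t^{0.95}.
\end{equation}

\emph{Lower bound.} Divide the ring into blocks of length $r\asymp t^{1/10}$. Let $\mathcal E=\E\sum(\Delta h)^2/r$, where $\Delta h$ runs over the increments across the blocks. Given the heights at its ends, the inverse spectral gap and the logarithmic Sobolev constant of the exchange dynamics in a block are at most $Cr^2$ and $Cr^3$. Under the uniform law the block contains $r/4-(\Delta h)^2/4r+O(1)$ local minima on average. The term $B$ contributes at most $C\sqrt{ND}$ to the mean growth rate. Therefore
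\begin{gather*}
Nm'=\tfrac12\mathcal E+O\big(N/r+r^2\sqrt{ND}\big),\\
Ns\le C\mathcal E+Cr^3D+C(N/r)\log T .
\end{gather*}
Integrate over $[0,t]$, using $\int D\le CN$ and the monotonicity of $s$.

\emph{Upper bound.} Let $u=t-t'$ and $\gamma=c/t$. For the TASEP started from any $h$ put $l(y)=\min_{|z-y|\le u}h(z)+u/2-h_u(y)$. We claim that
\begin{equation}\label{bk}
\E\exp\Big(\gamma\sum_yl(y)\Big)\le2\exp(\gamma Nu^{0.9}).
\end{equation}
Group the sites with $l(y)\ge u^{0.9}$ according to their leftmost minimizer $z$ in (\ref{var}). For such a pair $|y-z|\le u$ and
\[
p_u(y-z)-W_u(z,y)\ge l(y)+(y-z)^2/2u .
\]
Let $b_z\le u$ be the largest value of the left side in the group of $z$. The group then contributes at most $C\sqrt u\,b_z^{3/2}$ to $\sum l(y)$. Optimal paths of different groups are disjoint. They have fewer than $u/2$ steps, so (\ref{tail}) applies to each. By the van den Berg--Kesten inequality~\cite{vdB}, the exponential moment of the total contribution is at most
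\[
\prod_z\Big(1+C\sum_y\sum_{u^{0.9}-1\le b\le u}e^{C\gamma\sqrt u\,b^{3/2}-c\,b^{3/2}/\sqrt u}\Big)\le2,
\]
provided that $\gamma t$ is small. This proves (\ref{bk}).

Let $\Phi=-\gamma\sum_yh(y)$ and $v_s=P^0_{t-s}e^\Phi$. The number of sites affected by a flip is bounded by the width of its light cone. This width is increasing in the clocks, while $e^\Phi$ is decreasing. The inequalities of Jensen and Harris thus give $|\nabla\log v|\le C\gamma t\le C$. By Lemma~\ref{LemCrude},
\[
\E\Phi(h_t)\le\E\log v_{t'}(h_{t'})+CN(s(t')-s(t)).
\]
We have $\E\|h_{t'}-h_0\|_\infty\le Ct'$. By (\ref{adm}), $h_0$ varies by at most $t'$ over a distance $t$. Now (\ref{bk}) gives the upper bound in (\ref{lag}).

\emph{Conclusion.} By (\ref{lag}), $s(t)\le\theta s(t')+Ct'/t+Ct^{-0.05}$ for some $\theta<1$. Start from $t'=T^{1/3-\beta/4}$ and iterate $C\log(1/\varepsilon)$ times with $t/t'=\varepsilon^{-2}$. The total time ratio is $T^{o(1)}$, so $s(t_1)\le C\varepsilon^2$.

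Cut the ring into windows of length about $t_1/\varepsilon^2$, separated by gaps of length $Ct_1$. By the light cone bound, the particle configurations in the windows at time $t_1$ coincide w.o.p.\ with independent ones. By superadditivity, their relative entropies with respect to the Bernoulli measure add up to at most $C\varepsilon^2N$. Apply Hoeffding's inequality to the positive parts of their log-densities: w.o.p.\ the sum is at most $C\varepsilon^2N$. The gaps contain at most $C\varepsilon^2N$ sites. On these events each $h$ therefore has probability at most $e^{C\varepsilon^2N}2^{-N}$.
\end{proof}

\subsubsection*{Small sets}
The next lemma says that the TASEP cannot keep a function concentrated on a small set of flat profiles. Its central step is a revealment argument, as in~\cite{BKS}.

\begin{lem}\label{LemSmall}
Let $M,M'$ be powers of $\log T$, and let $H$ exceed a sufficiently large power of $\log T$, depending on them. Let $\ell\ge\exp((\log T)^{1/3})$ and $N=M\ell H$. Put $\tau=\lfloor\ell^{3/2}/\log T\rfloor$ and $\lambda_1^2=1/(M\ell\log T)$. If $E\subset\Lip(\lambda_1,M'\sqrt\ell)$ and $\mu(E)\le e^{-H/32}$, then $\|P_\tau^{0*}\Id_E\|$ is bounded away from $1$ as $T\to\infty$.
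\end{lem}
\begin{proof}
Suppose that $\|P^{0*}_\tau\psi\|\to1$ along a sequence of unit vectors $\psi\ge0$ supported on $E$. By (\ref{sector}) there is $u\in[\tau/3,\tau/2]$ such that $\phi=P^{0*}_u\psi$ has $\|\nabla\phi\|=o(1)$.

Let $\eta=1/30$. Choose a power of two $R\asymp\ell H^\eta$. Put $r=1$ if $\ell\le H^{2\eta}$; otherwise let $r\asymp\ell H^{-\eta}$ be a power of two. Thus $cH^\eta\le R/r\le CH^{3\eta}$. Let $E_1$ and $E_2$ be the conditional expectations given the heights on $2r\Z$ and on $(r+2r\Z)\cup R\Z$, respectively.

\emph{Step 1: the support of $\phi$.} Use Lemma~\ref{LemT} with $\lambda=KM'\ell^{-1/2}$. Started in $E$, the TASEP at time $u$ has the following properties with probability $1-o(1)$.
\begin{enumerate}
\item[(i)] $h\in\Lip(\lambda_1,KM'\sqrt\ell)$, and $h$ varies by at most $K\sqrt r$ over a distance $2r$.
\item[(ii)] If $r>1$, then for every $x\in r\Z$ we have $h(x+4^j)-h(x)\le C_02^j$ for at least half of the $j$ with $\ell H^{-\eta/2}\le4^j\le\lambda^{-2}$.
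\end{enumerate}
Property (i) follows from Lemma~\ref{LemT}(a) and (\ref{holder}). In (ii) there are $n\ge c\log H$ scales, and the increments of $h$ are dominated by those of $Z^+$. The sum of $2^{-j}(Z^+(x+4^j)-Z^+(x))$ over any set of these scales has mean and sub-Gaussian variance at most $Cn$. For large $C_0$, (ii) thus fails at a given $x$ with probability at most $H^{-3}$, and there are at most $H^2$ points $x$.

By Cauchy--Schwarz, $\phi^2\le(P_u^{0*}\Id_E)(P_u^{0*}\psi^2)$. So $\phi$ is within $o(1)$ of a function $\phi'$ supported on a set $E'$ with $\mu(E')\le e^{-H/40}$, all of whose elements satisfy (i) and (ii).

\emph{Step 2: $\|\phi-E_i\phi\|=o(1)$ for $i=1,2$.} If $r=1$, this norm is at most $\|\nabla\phi\|$. Let $r>1$, and consider an atom for $E_i$ which meets $E'$. On it the blocks between grid points are independent. Restrict each block to paths of oscillation at most $3K\sqrt r$. This preserves independence and removes a negligible fraction of the atom.

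Fix the clocks of a TASEP of duration $\tau-u$. Call a block \emph{relevant} if, for some allowed configuration in the atom and some $y$, it contains a minimizer of (\ref{var}). The final height depends on the relevant blocks only. Suppose that the block with left end $x$ is relevant, and apply Lemma~\ref{LemT}(b),(c) to the first argument of $W$. By (i) and (ii), off a negligible event, a walk with drift $30\lambda$ satisfies
\[
Z(x+4^j)-Z(x)\ge-(C_0+1)2^j
\]
at $n/2$ prescribed scales. By the central limit theorem along widely separated scales, this has probability $o(1)$, uniformly in the block and the atom.

Let $w$ be a unit vector, and expand $w(h_{\tau-u})$, for fixed clocks, in the Efron--Stein decomposition over blocks. The component indexed by a nonempty set of blocks vanishes unless all of them are relevant. Average over the clocks and use Cauchy--Schwarz. The variance of $P^0_{\tau-u}w$ on the restricted atom is then at most $o(1)$ times the mean of $P^0_{\tau-u}w^2$. Summing over atoms, we find $\langle\phi',P^0_{\tau-u}w\rangle\le\|E_i\phi'\|+o(1)$. The supremum of the left side over $w$ tends to $1$, and the claim follows.

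\emph{Step 3: the scale $R$.} Given the heights on $R\Z$, both $E_i$ are tensor products over the $R$-blocks. By bubble sort, any permutation of an $R$-block is a product of $C(R/r)^2$ permutations, each inside a block of one of the two grids. So a function $w$ of mean zero on an $R$-block satisfies $\|w\|\le C(R/r)^2\max_i\|w-E_iw\|$. On such functions $E_1E_2$ has norm at most $1-c(r/R)^4$.

Decompose $\phi$ in the Efron--Stein sense over $R$-blocks. The components involving at least $d=(R/r)^5$ blocks are multiplied by $o(1)$ under $E_1E_2$. By Step~2, almost all the norm of $E_1\phi'$ lies in components indexed by sets $U$ of fewer than $d$ blocks.

The norm of such a component is at most $\|\E_\mu[\phi'\,|\,\mathcal F_U]\|$, where $\mathcal F_U$ records the heights on $R\Z$ and those on $2r\Z$ inside $U$. The measure of an atom of $\mathcal F_U$ is a product of random walk transition probabilities. If the atom meets $E'$, then by (i) this measure is at least
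\[
\exp\big(-CN\lambda_1^2-KM'^2N/R-KdR/r\big)=e^{-o(H)} .
\]
Hence $\|\E_\mu[\phi'\,|\,\mathcal F_U]\|^2\le e^{o(H)}\mu(E')$. There are at most $N^d=e^{o(H)}$ sets $U$, so these components have total norm $o(1)$. This is a contradiction.
\end{proof}

\subsubsection*{One step of the decay}
\begin{prop}\label{PropDecay}
For every power $M$ of $\log T$ there is a power $\Lambda$ with the following property. Let $H\ge\Lambda$, $t/H\ge\exp((\log T)^{0.35})$ and $N=Mt^{2/3}H^{1/3}$. Suppose that the entropy at time $t$ is at most $H$, and that w.o.p.\ $\osc h_t$ and $\osc h_{2t}$ are at most $t^{1/3}H^{2/3}/\Lambda$. Then the entropy at time $4t$ is at most $H/16$.
\end{prop}
\begin{proof}
Put $\ell=(t/H)^{2/3}$, so that $N=M\ell H$ and $t^{1/3}H^{2/3}=t/\ell$. Let $M_1$ be a large power of $\log T$, and take $\Lambda$ much larger. Divide $[2t,4t]$ by a grid of integer spacing about $KM_1t/H$. For every integer offset of the grid, Corollary~\ref{CorComp} gives $\sum\xi(I)\le Kt/(\ell M_1^{1/3})$ w.o.p.

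Let $\lambda^2=K/(\ell M_1^{1/3})$, with a larger $K$. By the maximal inequality, all but a fraction $o(1)$ of the grid points $s\in[3t,4t]$ have the property that the sum of the $\xi(I)$ over any stretch of the grid ending at $s$ is at most $\lambda^2$ times its length. Apply Lemma~\ref{LemSlope} from time $2t$, with division points at dyadic multiples of the spacing before $s$. If $M_1$ is large, we obtain, in the notation of Lemma~\ref{LemSmall} with $M'=KM_1$,
\begin{equation}\label{most}
h_s\in\Lip(\lambda_1,M'\sqrt\ell)\ \text{ for all but a fraction $o(1)$ of the integers }s\in[3t,4t].
\end{equation}

Let $f_s$ be the $\mu$-density of $h_s$. The set $\{f_{4t}>e^{H/16}\}$ has measure at most $e^{-H/16}$. So the probability of ending in it while $f_s(h_s)<e^{H/32}$ is at most $e^{-H/32}$ for each $s$. Let $\Gamma$ be the event that $f_{4t}(h_{4t})>e^{H/16}$, that $f_s(h_s)\ge e^{H/32}$ at all integer times in $[3t,4t]$, and that (\ref{most}) and the events in the hypotheses hold. It suffices to show that $\Pb(\Gamma)<e^{-\log^4T}$.

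Suppose not, and apply (\ref{hell}) to $\Qb=\Pb(\cdot\,|\,\Gamma)$, with $u=\tau$ as in Lemma~\ref{LemSmall}. The average of its right side over integers $s\in[3t,4t-\tau]$ is at most $C\tau H/t=o(1)$. In view of (\ref{most}), there is an $s$ such that $\|P_\tau^*\sqrt{g_s}\|=1-o(1)$ and $\sqrt{g_s}$ is within $o(1)$ of a unit vector $\psi$ supported on
\[
E=\Lip(\lambda_1,M'\sqrt\ell)\cap\{f_s\ge e^{H/32}\}.
\]
Differentiating the left side below and using (\ref{sector}), we get
\[
\|P_\tau^*\psi-P_\tau^{0*}\psi\|^2\le C\int_0^\tau\|\nabla P_v^*\psi\|^2dv\le C\big(1-\|P^*_\tau\psi\|^2\big)=o(1).
\]
This contradicts Lemma~\ref{LemSmall}.
\end{proof}

\section{Locality}\label{SLoc}

\begin{prop}\label{PropLoc}
Let $H\ge K$, $u\ge1$ and $R=Ku^{2/3}H^{1/3}$. For every function $F$ of the heights in $[-n,n]$ with $|F|\le1$, there is a function $\tilde F$ of the heights in $[-n-R,n+R]$, with $|\tilde F|\le1$, which has the following property. On every ring with $N>4(n+R)$ on which the entropy at time $t$ is at most $H$, the quantity $\E|P_uF(h_t)-\tilde F(h_t)|$ is negligible.
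\end{prop}
\begin{proof}
If $H\ge u$, this is the light cone bound. Otherwise put $\tau=u/H$. We work on an auxiliary ring with about $T^2$ sites and an arbitrary number of particles. The reference measure is counting measure for $h(0)$ times the Bernoulli$(1/2)$ measure; (\ref{sector}) still holds. Let $\Pi_k$ be the conditional expectation given the heights in $[-k,k]$ if $k<T^{3/2}$, and the identity otherwise.

\emph{Step 1: the TASEP.} We claim that for $v\le\tau$ and all $k,l$,
\begin{equation}\label{offdiag}
\|(1-\Pi_{k+l})P^0_v\Pi_k\|\le T^Ce^{-cl\tau^{-2/3}}.
\end{equation}
Let $g=\Pi_kg$ and $\Pi_{k+l}f=0$. Let $h'$ be obtained from $h$ by resampling outside $[-k-l,k+l]$, and run both with the same clocks. Then
\begin{equation}\label{resample}
\langle f,P_v^0g\rangle=\int f(h)\big(g(h_v)-g(h'_v)\big).
\end{equation}
For $l\ge Cv$ the light cone bound gives (\ref{offdiag}). In the other cases we may decrease $l$ by a constant factor and assume $\tau^{2/3}\le l\le v/10$. The light cone also allows us to argue as on $\Z$.

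Put $b=l^2/(100v)$. Call the clocks good if $|W_v(z,y)-p_v(y-z)|\le b$ for all relevant $y,z$. Call a function flat beyond $j$ if $|h(y)-h(j)|\le b(1+(y-j)/l)$ for $y\ge j$, and symmetrically to the left of $-j$. Each property fails with probability at most $p=T^Ce^{-cl^3/v^2}$.

Suppose that the clocks are good, $h_v$ is flat beyond $k$, and $h'$ is flat beyond $k+l$. Normalize $h_v(k)=v/2$. From $h(z)\ge h_v(z)-W_v(z,z)$ and the flatness of $h'$, both $h(z)$ and $h'(z)$ are at least $-4b(z-k)/l$ for $z\ge k+l$. For these $z$ we have $W_v(z,k)\ge v/2+49b(z-k)/l$. So they give values strictly larger than $h_v(k)$ in (\ref{var}), for $h$ and for $h'$. The same is true on the left. By the crossing inequality (\ref{monge}), $h_v=h'_v$ on $[-k,k]$.

Consider the term $f(h)g(h_v)$ of (\ref{resample}) on the event $g(h_v)\ne g(h'_v)$. There one of the three properties fails. The first and the third fail with conditional probability at most $p$ given $h$. The second fails with conditional probability at most $p$ given $h_v$ on $[-k,k]$. By Cauchy--Schwarz the term is at most $C\sqrt p\,\|f\|\|g\|$. For the term $f(h)g(h'_v)$ exchange $h$ and $h'$; the flatness of $h$ beyond $k+l$ is independent of $h'_v$. This proves (\ref{offdiag}). By symmetry it holds for $P_v^{0*}$ as well.

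\emph{Step 2: the lattice gas.} We use a Combes--Thomas argument~\cite{CT}. Let $\mathsf X=\sum_kk(\Pi_k-\Pi_{k-1})$. On edge functions define $\Pi_k$ and $\mathsf X$ in the same way, except that $\Pi_kF(\cdot,x)=0$ for $|x|\ge k$ when $k<T^{3/2}$. For any operator $O$ write $O_\alpha=e^{\alpha\mathsf X}Oe^{-\alpha\mathsf X}$. The operators $\nabla$, $\nabla^*$ and $\A$ change $\mathsf X$ by a bounded amount. In particular $\|\A_\alpha-\A\|\le C|\alpha|$ for $|\alpha|\le1$.

By (\ref{offdiag}), $\|(P^0_v)_\alpha\|\le T^{C(1+v/\tau)}$ for $|\Re\alpha|\le\alpha_0=c\tau^{-2/3}$. Let $\Re\zeta\ge C\tau^{-1}\log T$, $\Rs=(\zeta-L_0)^{-1}$ and $\Theta=\nabla\Rs\nabla^*$. Then $\|\Rs_\alpha\|+\|\Theta_\alpha\|\le T^C$ in this strip, and $\|\Theta_\alpha\|\le2$ for imaginary $\alpha$. By the three lines theorem, $\|\Theta_\alpha\|\le C$ for $|\Re\alpha|\le\alpha_0/\log T$. By Cauchy's estimate, $\|\Theta_\alpha-\Theta\|$ is as small as we like for $\alpha=c\alpha_0/\log T$ with $c$ small.

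The operator $(1+\A\Theta)^{-1}=1-\A\nabla(\zeta-L)^{-1}\nabla^*$ is bounded by (\ref{sector}). Hence so is $(1+\A_\alpha\Theta_\alpha)^{-1}$. From
\[
(\zeta-L)^{-1}=\Rs-\Rs\nabla^*(1+\A\Theta)^{-1}\A\nabla\Rs
\]
we get $\|(\zeta-L_\alpha)^{-1}\|\le T^C$. Since $\|L_\alpha\|\le T^C$, a contour integral yields $\|(P_v)_\alpha\|\le T^{C(1+v/\tau)}$. As $R\tau^{-2/3}=KH$, we conclude that
\begin{equation}\label{loc}
\|(1-\Pi_{n+R/2})P_v\Pi_n\|\le e^{-H},\qquad v\le u .
\end{equation}

\emph{Step 3.} We may assume that $F$ vanishes for $|h(0)|>T^3$. Put $w_v=\Pi_{n+R}P_vF$ and $\tilde F=w_u$. The function $(\partial_v-L)w_v$ is local, and it is the same on every ring considered. It is bounded by $T^C$, and by (\ref{loc}) its $L^2$ norm is at most $T^Ce^{-H}$. On the window, the marginal of the ring measure $\mu$ is dominated by the reference measure. By the entropy bound, the mean of $|(\partial_v-L)w_v|$ at times after $t$ is negligible. Dynkin's formula ends the proof.
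\end{proof}

\section{Induction over scales}\label{SInd}

\begin{proof}[Proof of Theorem~\ref{ThmMain}]
Given admissible data, a site $x_0$ and a size $N$, keep the data within $N/4$ of $x_0$ and extend them by repeated reflection. This gives admissible data on the ring of size $N$. All statements below are uniform over admissible data on rings. Put
\[
a=T^{1/3}/\log T,\qquad t_0=a\varepsilon^{-1/2},\qquad H_M(N,t)=\frac{N^3}{M^3t^2}.
\]
We call the times $2^jt_0$, $j\ge0$, dyadic. Let $t_*$ be the last dyadic time below $T/\log^{C_*}T$. A power $\Lambda_0$ of $\log T$ is fixed in Step~3, independently of $C_*$. We then take $C_*$ large. In particular $t_*\le a^3$, and admissible data vary by at most $a/\log^2T$ over a distance $2\Lambda_0\sqrt{at_*}$. We prove by induction, for dyadic $t=2^jt_0\le t_*$:
\begin{quote}
$(\mathrm D_t)$ \ On every ring with $N\ge\Lambda_0\sqrt{at}$, w.o.p.
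\[
\|h_t-h_0-t/2\|_\infty\le2(j+1)a/\log^2T\le a.
\]
\end{quote}

\emph{Step 1: the times $t_0$ and $2t_0$.} By the light cone bound we may assume $N\le Ct_0$. Proposition~\ref{PropBase} and Lemma~\ref{LemMarks} give
\[
\xi([t_1,t])\le K\varepsilon^{2/3}t_0=K\varepsilon^{1/6}a.
\]
Both $\|h_{t_1}-h_0\|_\infty$ and $\osc h_0$ are at most $Ct_1$. This proves $(\mathrm D_{t_0})$ and $(\mathrm D_{2t_0})$.

\emph{Step 2: entropy.} For each $M$ there is a power $\Lambda(M)$ with the following property. If (D) holds up to time $t$ and $N\ge\max(\Lambda(M),\Lambda_0)\sqrt{at}$, then the entropy is at most $H_M(N,s)$ at every dyadic time $s\le t$.

If $N\ge\varepsilon^{1/4}s$, then $H_M(N,s)\ge\varepsilon N$, and Proposition~\ref{PropBase} gives the bound already at time $t_1$. This covers $s=t_0$ and $s=2t_0$. Otherwise we use induction on $s$ and apply Proposition~\ref{PropDecay} at time $s'=s/4$, with $H=H_M(N,s')$. We have $s'/H\ge c\varepsilon^{-3/4}$ and $H\ge\Lambda(M)^3/M^3$. By (D), the oscillations at times $s'$ and $2s'$ are at most
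\[
3a+N\sqrt{a/s'}\le\frac{4N^2}{\Lambda(M)s'}=\frac{4M^2}{\Lambda(M)}\,s'^{1/3}H^{2/3}.
\]
So the hypotheses hold if $\Lambda(M)$ is large. The conclusion is the bound $H/16=H_M(N,s)$.

\emph{Step 3: changing the ring.} Consider rings of sizes $N$ and $2N$ as in Step~2, with data that agree within $N/4$ of $x_0$. Use the light cone bound on $[0,t_1]$. Use Proposition~\ref{PropLoc} on $[t_1,t_0]$ and on each dyadic interval $[s,2s]$ with $s\le t$. Since $s^{2/3}H_M(N,s)^{1/3}=N/M$, the window grows by at most $KN/M$ in total. This is less than $N/16$ if $M\ge M_0$, for a suitable power $M_0$. Then the laws of $h_{2t}$ within $N/8$ of $x_0$ agree on the two rings, up to a negligible error. By repeated halving, any larger ring can be replaced near $x_0$ by the ring of size $N$. We set $\Lambda_0=\Lambda(M_0)$.

\emph{Step 4: the induction step.} Assume (D) up to time $t$, where $2t_0\le t\le t_*/2$. By Step~3 and a union bound over $x_0$, it suffices to prove $(\mathrm D_{2t})$ on the smallest allowed ring. Apply Corollary~\ref{CorComp} at time $t/2$, with $H=H_{M_0}(N,t/2)$, a power $M_1$, and the single interval $[t,2t]$. We obtain
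\[
\xi([t,2t])\le KM_1^{-1/3}N^2/t\le K\Lambda_0^2M_1^{-1/3}a\le a/\log^2T
\]
if $M_1$ is large. The entropy and oscillation hypotheses are checked as in Step~2. Moreover $t/(M_1H)\ge\varepsilon^{-1/2}$, and $H\ge(a^3/t_*)^{1/2}\ge KM_1$ if $C_*$ is large.

Now $\min h\le S_th-t/2\le\max h$, and $\osc h_0\le a/\log^2T$ on this ring. The bound in (D) thus grows by at most $2a/\log^2T$. There are $O(\log T)$ steps, so the exceptional probabilities remain negligible. This proves $(\mathrm D_{t_*})$.

\emph{Step 5: macroscopic times.} Let $T'=2s_kT$ and $M=K(T'/t_*)^{2/3}$, which is bounded by a power of $\log T$. Let $N$ be $T^{2/3}$ times a sufficiently large power of $\log T$, rounded to a power of two. By Step~2, on every ring of size $N'\ge N$ the entropy at time $t_*$ is at most $H_M(N',t_*)$. In Proposition~\ref{PropLoc}, the time from $t_*$ to $T'$ then enlarges the window by $o(N')$. Apply that proposition successively between the observation times, and continue as in Step~3. Since the light cone bound reduces $\Z$ to the largest ring, the expectation in the theorem may be computed on the ring of size $N$.

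On this ring the entropy from time $t_*/2$ on is at most a power $H$ of $\log T$. By the Gaussian tails of the increments under $\mu$, $\osc h_t\le C\sqrt{NH}$ w.o.p.\ at each such time. After increasing $H$, Proposition~\ref{PropComp} applies at all dyadic times in $[t_*/2,T']$, with any power $M$.

Let $\Phi$ be $1$-Lipschitz and let $[t,t']\subset[t_*,T']$ lie between two consecutive dyadic times. Let $\Gamma_0$ be the event that $(P_{t'-t}\Phi-P^0_{t'-t}\Phi)(h_t)$ has a given sign. If $\Pb(\Gamma_0)<T^{-4}$, it can be neglected. Otherwise use (\ref{comp}) for $\pm\Phi$, with $\Gamma=\Gamma_0\cap\Omega$ and $M$ large. This yields
\[
\E\big|P_{t'-t}\Phi(h_t)-P^0_{t'-t}\Phi(h_t)\big|\le T^{1/3}/\log T .
\]
The dyadic times and the observation times divide $[t_*,T']$ into $O(\log\log T)$ intervals. The TASEP preserves Lipschitz constants, and products of bounded Lipschitz functions are Lipschitz. Working backwards, we can therefore replace $L$ by $L_0$ on all of $[t_*,T']$, changing $\E\prod_iF_i$ by $o(1)$.

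Finally, by $(\mathrm D_{t_*})$ we can replace $h_{t_*}$ by $h_0+2\lfloor t_*/4\rfloor$, with a further error $O(aT^{-1/3})=o(1)$. The resulting quantity does not depend on $L$. The TASEP itself satisfies (A), and the parameters can be chosen to serve both models. This proves the theorem.
\end{proof}

\appendix
\section{Comparison with stationary profiles}\label{AppT}

Two paths that cross can exchange their tails. Hence, for $z\le z'$ and $y\le y'$,
\begin{equation}\label{monge}
W_u(z,y)+W_u(z',y')\le W_u(z,y')+W_u(z',y).
\end{equation}

\begin{proof}[Proof of Lemma~\ref{LemT}]
Extend the clocks in each window of $N$ sites independently to $\Z$. By (\ref{tail}), a union bound and a bound on the number of rings per unit time, w.o.p.\ $|W-p|\le Ku^{1/3}$ in all these environments, for all subintervals of $[0,u]$ and all relevant endpoints.

Cut a path on the ring whenever it has moved $N/8$ from the previous cut. Put $\Delta=p_u(N/8)-u/2$, which is much larger than $Ku^{1/3}$. A path from $z$ to $y$ with $j$ cuts costs at least
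\[
\max\{p_u(y-z),\,u/2+j\Delta\}-(j+1)Ku^{1/3}.
\]
For the same reason, an optimal path on $\Z$ with displacement at most $N/16$ stays within $N/4$ of its starting point. Concatenating eight such paths gives $W_u(z,y)\le p_u(y-z)+Ku^{1/3}$ on the ring for $|y-z|\le N/2$. Since $h$ is periodic and $p_u(N/2)\le u/2+16\Delta$, optimal paths have at most $20$ cuts. This proves (a).

Under the hypothesis of (b), or between two points within $11\lambda u$ of $x$, optimal paths have no cut, because $\lambda N\le Cc\Delta$ with $c$ small. The distance $d$ of a minimizer then satisfies $p_u(d)-u/2\le\lambda d+\lambda^2u+Ku^{1/3}$, which gives (b). It also follows that (c) may be proved on $\Z$.

Run, with the same clocks, the stationary two-class TASEP in which the first class has density $1/2-15\lambda$ and both classes together have density $1/2+15\lambda$. Let $Z^+$ and $Z^-$ be the two corresponding height functions at time $u$. By Gaussian tail bounds on the initial walks, the minimizers for $Z^\pm(y)$ lie w.o.p.\ within $Ku^{2/3}\le\lambda u$ of $y\mp30\lambda u$. Let $z^+$ be a minimizer for $Z^+(y+1)$. Then $z^+\le z$, and (\ref{monge}) gives
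\[
W_u(z,y+1)-W_u(z,y)\le W_u(z^+,y+1)-W_u(z^+,y)\le Z^+(y+1)-Z^+(y).
\]
The lower bound is symmetric.

By~\cite{FM}, the stationary law is that of a queue running from right to left. Its service times are the sites occupied by either class, and its departures are the first-class particles. Departures to the right of $x$ are functions of arrivals and services to the right of $x$. They are thus independent of the services to the left of $x$.
\end{proof}

\section{Two Brownian motions separated by a curve}

Rough functions were defined in the proof of Lemma~\ref{LemOrth}.

\begin{lem}\label{LemBM}
Let $1\le\sigma\le r^{1/8}$, and let $Y_1,Y_2$ be independent Brownian motions started at $\sigma$. For every continuous $g$ with $g(0)=0$,
\[
\Pb(Y_1+g\ge0,\ Y_2-g\ge0\text{ on }[0,r])\le C\sigma^2r^{-1}.
\]
If $g$ is rough, the bound improves to $C\sigma^2r^{-1-c}$, where $C,c$ depend on $\delta$.
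\end{lem}
\begin{proof}
The processes $U=(Y_1+Y_2)/2$ and $D=(Y_1-Y_2)/2$ are independent, and the event is $\{|D+g|\le U\}$. Let $J$ be the number of scales $j$ for which, on $[4^j,2\cdot4^j]$, the oscillation of $g$ is at least $\delta2^j$ and $U\le\delta2^j/4$.

Fix $U$. The set $\mathcal C=\{d:|d+g|\le U\}$ is a translate of a symmetric convex set. Its elements oscillate by at least $\delta2^j/2$ at each of these $J$ scales, so their squared Cameron--Martin norm is at least $c\delta^2J$. Let $d_0$ be the element of least norm; then $\langle d-d_0,d_0\rangle\ge0$ on $\mathcal C$. Shifting by $d_0$ and applying Anderson's inequality gives
\[
\Pb(D\in\mathcal C\,|\,U)\le e^{-cJ}\,\Pb(|D|\le U\,|\,U).
\]
This is a standard Gaussian shift inequality, see~\cite{KL}; one argues first with finitely many times.

The event $\{|D|\le U\}$ is $\{Y_1,Y_2\ge0\}$. Under the Doob transform, $Y_1,Y_2$ become independent three-dimensional Bessel processes. With $\hat\E$ their expectation, our probability is at most
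\[
\sigma^2\,\hat\E\Big[\frac{e^{-cJ}}{Y_1(r)Y_2(r)}\Big]\le C\sigma^2r^{-1}\big(\hat\E e^{-2cJ}\big)^{1/2}.
\]
This proves the first bound.

Both Bessel processes can be bounded by $\sigma+|\mathbf Y|$, where $\mathbf Y$ is a six-dimensional Brownian motion from the origin. The rescaled paths $(2^{-j}\mathbf Y(4^jv))_{1\le v\le2}$ form a stationary Markov chain in $j$. Its transition operator has norm $2^{-1/2}$ on functions of mean zero. The event that such a path stays in the ball of radius $\delta/8$ has positive probability. So the transition operator, multiplied by $e^{-2c}$ on this event, has norm strictly less than $1$. If $g$ is rough, this factor occurs at least $c\log r$ times. Hence $\hat\E e^{-2cJ}\le Cr^{-c}$.
\end{proof}

\end{document}
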